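\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{teor}{Theorem}[section]
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{cor}[teor]{Corollary}

\newcommand{\Cliff}{\operatorname{Cliff}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pf}[1][]{\medskip\noindent\textbf{Proof#1.} }
\newcommand{\fine}{\hspace*{\fill}\textsc{Q.E.D.}\medskip}

\begin{document}

\title{Semistable bundles and the Clifford index of a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We bound from below the higher rank Clifford indices of an
arbitrary curve by means of maps to Grassmannians. The principal result says
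that if $C$ is a smooth complex projective curve of genus at least $4$ and
Clifford index $c$, then for every rank $r$
\begin{equation*}
  \Cliff_r(C)\ \geq\ \sqrt{2c}-1 .
\end{equation*}
As a bound independent of $r$ this is asymptotically optimal up to a factor
$2$.

For $r\geq4$ and $c\geq 2r^2$ we find the exact minimum of $\Cliff_r$ among
curves of Clifford index $c$, namely $c/r+2r-2$. We also prove Mercat's
conjecture, in all ranks, for every curve of genus at least $(c+2)^2$ which
is not a covering of small degree.
\end{abstract}

\section{Introduction and statement of the results}

After the genus, the Clifford index is the basic invariant governing the
special linear series on an algebraic curve. One would like to know to what
extent it also governs the sections of vector bundles. Let $C$ be a smooth
connected complex projective curve of genus $g\geq4$. For a bundle $E$ of
rank $r$ and slope $\mu(E)$ put
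\begin{equation*}
  \gamma(E)=\mu(E)-2\,\frac{h^0(E)}{r}+2 .
\end{equation*}
We say that $E$ \emph{contributes} if it is semistable, $\mu(E)\leq g-1$ and
$h^0(E)\geq 2r$. Lange and Newstead \cite{LN1} defined $\Cliff_r(C)$ as the
minimum of $\gamma(E)$ over the contributing bundles of rank $r$. Thus
$c=\Cliff_1(C)$ is the classical Clifford index, and direct sums show that
$\Cliff_r(C)\leq c$.

The equality $\Cliff_r(C)=c$ is known as Mercat's conjecture \cite{Me,LN1}.
It holds for smooth plane curves \cite{FL} and, in rank two, for general
curves \cite{BF}, but it fails for many curves on K3 surfaces
\cite{LMN,FO,FL}. Accordingly Newstead's list of open questions
\cite[\S3]{Ne} asks for which curves the conjecture holds and, more
generally, for a good lower bound for $\Cliff_r(C)$.

In rank two the second problem is solved. One has
\begin{equation}\label{ranktwo}
  \Cliff_2(C)\geq\min\{c,\ c/2+2\},
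\end{equation}
and this is attained for every $c$ (see \cite[Prop.~3.8]{LN1} and
\cite{FO,LN3}). Estimates in rank three can be found in \cite{LN2}. These
results rest on a lemma of Paranjape and Ramanan \cite{PR} on the sections
of $\det E$, and the information carried by the determinant gets weaker as
the rank grows. To our knowledge the best bound valid for all curves and all
ranks has been
\begin{equation}\label{old}
  \Cliff_r(C)\geq\min\{c,2\},
\end{equation}
which follows from work of Re \cite{Re} and Mercat \cite{Me} (see
\cite[Props.~2.6 and 3.5]{LN1}). It leaves open whether $\inf_r\Cliff_r(C)$
must tend to infinity with $c$. The growth cannot be faster than $\sqrt c$:
Feyzbakhsh and Li \cite{FL} proved that
$\Cliff_r(C)=\frac2r(g-1-\lfloor g/r\rfloor)$ when $C$ generates the Picard
group of a K3 surface and $g\geq r^2\geq4$.

A semistable bundle with many sections gives rise to a map from $C$ to a
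Grassmannian, and this map can be chosen so that the slopes of both universal
bundles are under control. The aim of this paper is to show that these two
slopes constrain the curve, however large the Grassmannian is. The square
root then turns out to be the true order of growth.

\begin{teor}\label{main}
Let $C$ be a curve of genus $g\geq4$ and Clifford index $c$. Then for every
$r\geq1$
\begin{equation*}
  \Cliff_r(C)\geq\sqrt{2c}-1 .
\end{equation*}
On the other hand, for every $c\geq8$ there are a curve $C$ of Clifford index
$c$ and a rank $r$ such that $\Cliff_r(C)<2\sqrt{2c}-1$.
\end{teor}

When the rank does not exceed $\sqrt{c/2}$ we get the best possible bound,
apart from nine values of $c$ in rank three.

\begin{teor}\label{sharp}
Let $r\geq2$ and $c\geq2r^2$ be integers.
\begin{enumerate}
\item If $r=3$ assume also that $c\geq27$. Then every curve $C$ of Clifford
index $c$ satisfies
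\begin{equation*}
  \Cliff_r(C)\geq\frac cr+2r-2 .
\end{equation*}
\item There is a curve of genus $2c+1$ and Clifford index $c$ carrying a
stable bundle of rank $r$ and degree $c+2r^2$ with $h^0\geq2r$. In particular
the bound in 1.\ is attained.
\end{enumerate}
\end{teor}

For $r=2$ this is the known result recalled above. The extremal curves have
the smallest genus compatible with their Clifford index. Once the genus is
quadratic in $c$, only coverings can violate Mercat's conjecture:

\begin{teor}\label{mercat}
Let $C$ be a curve of Clifford index $c$ and genus $g\geq(c+2)^2$. Assume that
$C$ has no morphism of degree $m$ onto a smooth curve with $2\leq m\leq c+1$.
Then $\Cliff_r(C)=c$ for every $r$.
\end{teor}

The assumption on morphisms holds for instance if the Jacobian of $C$ is
simple. In rank two a statement of this kind, with a genus bound quadratic in
the gonality, is due to Farkas and Ortega (see \cite{FO} and \cite[\S3]{Ne}).

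Finally, the square root can be replaced by a linear function of the genus on
curves with a spectral gap. Here we combine our estimates with an eigenvalue
inequality of Arezzo, Ghigi and Loi \cite{AGL}.

\begin{teor}\label{spectral}
Give $C$ any smooth conformal metric, and let $\lambda_1$ be the first
positive eigenvalue of its Laplacian. Then for every $r$
\begin{equation*}
  \Cliff_r(C)\geq\frac{\lambda_1\Area(C)}{17\pi}-\frac32 .
\end{equation*}
For the hyperbolic metric the right hand side is
$\frac4{17}\lambda_1(g-1)-\frac32$.
\end{teor}

There are two main tools. The first is a genus bound for curves in
Grassmannians (Proposition \ref{genus}), which is effective when $h^0(E)/r$
is small. The second replaces $E$ by a line bundle whose degree is bounded
independently of $r$ (Proposition \ref{proj}), and is effective when
$h^0(E)/r$ is large. The questions that remain open are collected in the last
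section.

\section{The set-up and the proofs}

\subsection{Curves in Grassmannians}

For a nonzero bundle $F$ on a curve we denote by $\mu^+(F)$ and $\mu^-(F)$ the
largest and the smallest slope in its Harder--Narasimhan filtration. A nonzero
homomorphism $F\to F'$ forces $\mu^-(F)\leq\mu^+(F')$. In characteristic zero
pull-back by a finite map of smooth curves preserves semistability
\cite[Lemma 3.2.2]{HL}, so it multiplies $\mu^\pm$ by the degree of the map.
The last statement also holds for a constant map, whose degree we take to be
zero.

Let $V$ be a vector space and $\G(s,V)$ the Grassmannian of its
$s$-dimensional subspaces. A map $\varphi:C\to\G(s,V)$ amounts to an exact
sequence of vector bundles
\begin{equation}\label{taut}
  0\to S\to V\otimes\OO_C\to Q\to0,\qquad \rank S=s .
\end{equation}
The following proposition is proved by intersection theory on the square of
the curve, like the Castelnuovo--Severi inequality. The use of semistable
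kernel bundles to produce nef classes on this surface appears in the work of
Fulger and Murayama \cite{FM}.

\begin{prop}\label{genus}
Let $\varphi$ be nonconstant, and assume that $\mu^-(S)\geq-a$ and
$\mu^+(Q)\leq b$. Let $Y$ be the normalization of $\varphi(C)$, let $q$ be its
genus and let $m$ be the degree of $C\to Y$. Then $m\leq\min\{a,b\}$ and
\begin{equation*}
  q\leq\Bigl(\frac am-1\Bigr)\Bigl(\frac bm-1\Bigr).
\end{equation*}
\end{prop}

\pf The sequence \eqref{taut} is pulled back from $Y$, where the hypotheses
hold with $a/m$ and $b/m$. So we may work on $Y$ and assume $m=1$. Let
$p_1,p_2$ be the projections of $Y\times Y$, let $f_i$ be the numerical class
of a fibre of $p_i$, and let $\Delta$ be the diagonal. The composition
\begin{equation*}
  p_1^*S\to V\otimes\OO_{Y\times Y}\to p_2^*Q
\end{equation*}
vanishes at $(x,y)$ exactly when $S_x=S_y$. Since $Y$ is birational to its
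image, this happens on $\Delta$ and at finitely many other points. We get a
homomorphism $\psi:p_1^*S\to p_2^*Q(-\Delta)$ which does not vanish
identically on any irreducible curve $B\neq\Delta$. Pulling $\psi$ back to the
normalization of $B$ and comparing slopes we find
\begin{equation*}
  -a\,(f_1\cdot B)\leq b\,(f_2\cdot B)-\Delta\cdot B .
\end{equation*}
Thus the class $D=af_1+bf_2-\Delta$ satisfies $D\cdot B\geq0$. Taking for $B$
the two fibres gives $a,b\geq1$. Hence also $D\cdot\Delta=a+b+2q-2\geq0$, and
$D$ is nef. By Kleiman's theorem
\begin{equation*}
  0\leq D^2=2ab-2a-2b+2-2q=2\bigl((a-1)(b-1)-q\bigr).
\end{equation*}
\fine

\subsection{Determinants and the Clifford index}

We write $K$ for the canonical bundle of $C$, and \emph{generated} for
globally generated. By the Brill--Noether existence theorem \cite{ACGH} a
curve of genus $q$ has gonality at most $(q+3)/2$, and
\begin{equation*}
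  g-1\geq2c .
\end{equation*}
If $L$ is a line bundle with $h^0(L)\geq s+1\geq2$, then
\begin{equation}\label{line}
  \deg L\geq\min\{c+2s,\ g-1+s\}.
\end{equation}
Indeed the first bound holds by the definition of $c$ and Serre duality if
$h^1(L)\geq2$, and the second holds by Riemann--Roch if $h^1(L)\leq1$. In
particular $\gon(C)\geq c+2$. The next lemma is the standard dual span
construction \cite{PR,Bu}.

\begin{lemma}\label{span}
Let $S$ be a subbundle of rank $s\geq1$ of a trivial bundle, with $H^0(S)=0$.
Then $\det S^*$ is generated and $h^0(\det S^*)\geq s+1$.
\end{lemma}

\pf The bundle $S^*$ is generated. As $C$ is a curve, $s+1$ general sections
suffice to generate it. Dualizing the resulting surjection gives
$0\to S\to\OO_C^{s+1}\to\det S^*\to0$, and the last map is injective on global
sections. \fine

\begin{lemma}\label{dich}
Let $F$ be a generated bundle of rank $\rho$ with $H^0(F^*)=0$ and
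$h^0(F)\geq\rho+s$, where $s\geq2$ is an integer.
\begin{enumerate}
\item[(i)] If no proper subbundle $N\subset F$ has $h^0(N)>\rank N$, then
\[\deg F\geq\min\{c+2\rho s,\ g-1+\rho s\}.\]
\item[(ii)] Otherwise $\deg F\geq2s+\min\{2c,\ c+g-s\}$.
\end{enumerate}
In particular, if $\deg F\leq2c$ then we are in case (i) and
$\deg F\geq c+2\rho s$.
\end{lemma}

\pf (i) This is the argument of \cite[Lemma 3.9]{PR}. By assumption $\rho$
independent sections never lie in a proper subbundle. So the kernel of
\begin{equation}\label{gieseker}
  T_F:\Lambda^\rho H^0(F)\to H^0(\det F)
\end{equation}
contains no nonzero decomposable vector. The decomposable vectors form a cone
of dimension at least $\rho s+1$. Hence $h^0(\det F)\geq\rho s+1$ and
\eqref{line} applies.

(ii) Let $N$ be a proper subbundle with $h^0(N)>\rank N$ and let $N_0\subset N$
be the subsheaf generated by $H^0(N)$. We may replace $N$ by the saturation of
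$N_0$, so that $\deg N\geq\deg N_0$. The bundles $F_1=N_0$ and $F_2=F/N$ are
generated by the spaces of sections $W_1=H^0(N)$ and $W_2=H^0(F)/H^0(N)$. Put
$s_i=\dim W_i-\rank F_i$. Then $s_1\geq1$ and $s_1+s_2\geq s$. Also
$s_2\geq1$, because $F$ has no trivial quotient. Choose integers
$1\leq t_i\leq s_i$ with $t_1+t_2=s$. Lemma \ref{span}, applied to the kernel
of $W_i\otimes\OO_C\to F_i$, gives $h^0(\det F_i)\geq t_i+1$. By \eqref{line}
\begin{equation*}
  \deg F-2s\geq\sum_{i=1}^2\min\{c,\ g-1-t_i\}
  \geq\min\{2c,\ c+g-s,\ 2g-2-s\}.
\end{equation*}
The third term can be dropped since $g-2\geq c$.

For the last assertion note that $g-1+\rho s$ and the bound in (ii) both
exceed $2c$. \fine

\subsection{Vector bundles, stability and kernel bundles}

For a contributing bundle $E$ of rank $r$ we will always use the notation
\begin{equation}\label{notation}
  k=\frac{h^0(E)}r-1,\qquad\gamma=\gamma(E),\qquad
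  b=\mu(E)=2k+\gamma,\qquad a=\frac bk=2+\frac\gamma k .
\end{equation}
Thus $k\geq1$ and $b\leq g-1$, while $\gamma\geq0$ by \eqref{old}. The kernel
of the evaluation map of $E$ need not be semistable. The next lemma shows that
one can discard part of it without losing control of the quotient.

\begin{lemma}\label{kernel}
There are a subspace $V\subset H^0(E)$ and an exact sequence \eqref{taut} such
that $S\neq0$, $H^0(S)=0$, the fibres of $S$ span $V$, and
\begin{equation*}
  \mu^-(S)\geq-a,\qquad\mu^+(Q)\leq b .
\end{equation*}
The corresponding map to the Grassmannian is nonconstant.
\end{lemma}

\pf Let $M$ and $E_0$ be the kernel and the image of
$H^0(E)\otimes\OO_C\to E$. Then $H^0(M)=0$ and $\rank M\geq rk$. By
semistability $-\deg M=\deg E_0\leq rb$, so $\mu(M)\geq-a$. Let $S\subset M$ be
the first step of the Harder--Narasimhan filtration. It is semistable and
$-a\leq\mu(S)\leq0$. Let $V$ be the span of its fibres and
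$Q=(V\otimes\OO_C)/S$.

Evaluation induces a map $Q\to E$ whose kernel is contained in $M/S$. Nonzero
subsheaves of $M/S$ have slope less than $\mu(S)\leq0$, and those of $E$ have
slope at most $b$. Therefore $\mu^+(Q)\leq b$. The map to the Grassmannian is
nonconstant because $S$ has no sections. \fine

We now map $V$ to a small space of holomorphic differentials. This bounds the
rank of the image of $S$ while preserving the lower bound on its slope.

\begin{prop}\label{proj}
There are an integer $s$ and a generated line bundle $L$ on $C$ with
\begin{equation*}
  1\leq s\leq k+\gamma,\qquad h^0(L)\geq s+1,\qquad\deg L\leq as .
\end{equation*}
\end{prop}

\pf Take $V,S,Q$ as in Lemma \ref{kernel}. Put $\sigma=\rank S$,
$\rho=\rank Q$, $d=\deg Q=-\deg S$ and $\delta=(d-\sigma)/\rho$. We have
$d\leq a\sigma$ and $d\leq b\rho$, while $d\geq\sigma$ by Lemma \ref{span}.
Hence
\begin{equation*}
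  0\leq\delta\leq\frac d\rho\Bigl(1-\frac1a\Bigr)\leq b-k=k+\gamma<g-1 .
\end{equation*}
Since $H^0(S)=0$, the space $V$ injects into $H^0(Q)$. By Riemann--Roch
\begin{equation*}
  h^0(Q^*\otimes K)\geq(\rho+\sigma)-d+\rho(g-1)=\rho(g-\delta).
\end{equation*}
Let $Z$ be a general effective divisor of degree $g-1-\lfloor\delta\rfloor$.
Then $U=H^0(K(-Z))$ has dimension $\lfloor\delta\rfloor+1$, and
\begin{equation*}
  h^0(Q^*\otimes K(-Z))\geq\rho(g-\delta)-\rho\deg Z
  =\rho(\lfloor\delta\rfloor+1-\delta)>0 .
\end{equation*}
Choose a nonzero homomorphism $Q\to K(-Z)$. As $V$ generates $Q$, the induced
linear map $\tau:V\to U$ is nonzero.

Let $M'$ be the kernel of $U\otimes\OO_C\to K(-Z)$. It is a subbundle of
$U\otimes\OO_C$ of rank $\lfloor\delta\rfloor$ without sections, and $\tau$
maps $S$ into $M'$. The image $\tau(S)$ is nonzero because the fibres of $S$
span $V$. Let $S'$ be its saturation in $M'$ and $s=\rank S'$. Then
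$1\leq s\leq\delta$. Since $\tau(S)$ is a quotient of $S$ we have
$\deg S'\geq\deg\tau(S)\geq-as$. By Lemma \ref{span} we can take
$L=\det(S')^*$. \fine

\begin{cor}\label{alt}
At least one of the following holds:
\begin{enumerate}
\item[(A)] $c\leq\gamma\,(1+\gamma/k)$;
\item[(B)] $\gamma<k<2\gamma$ and $2c\leq(k+\gamma)^2/k\leq17\gamma/4$.
\end{enumerate}
In particular $c\leq17\gamma/8$ whenever $k\geq\gamma$.
\end{cor}

\pf Apply \eqref{line} to $L$. If $c+2s\leq as$, then
$c\leq(a-2)(k+\gamma)$, which is (A). Otherwise
\begin{equation}\label{caseB}
  2c\leq g-1\leq(a-1)s\leq\frac{(k+\gamma)^2}k .
\end{equation}
For $k\leq\gamma$ this again implies (A). Let $k>\gamma$. From
$2k+\gamma\leq g-1$ and \eqref{caseB} we get $k^2\leq k\gamma+\gamma^2$, that
is $k\leq\frac{1+\sqrt5}2\gamma$. The right hand side of \eqref{caseB}
increases with $k$ for $k\geq\gamma$, so it is at most
$(2+\sqrt5)\gamma\leq17\gamma/4$. \fine

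In the opposite range we will need the inequality
\begin{equation}\label{smallk}
  (a-1)(b-1)\leq(\gamma+1)^2+1\qquad\text{for }1\leq k\leq\gamma .
\end{equation}
To check it, note that the left hand side equals
$2k+3\gamma-1+\gamma(\gamma-1)/k$, which is convex in $k$. Its value at $k=1$
is $(\gamma+1)^2$, and its value at $k=\gamma$ is
$6\gamma-2=(\gamma+1)^2+1-(\gamma-2)^2$.

\subsection{The proofs}

\pf[ of Theorem \ref{main}] Let $E$ be a contributing bundle. We have to show
that $2c\leq(\gamma+1)^2$. This is clear if $c\leq\gamma$, so by \eqref{old} we
may assume $\gamma\geq2$.

Suppose first that $k\geq\gamma$ and apply Corollary \ref{alt}. In case (A) we
have $2c\leq4\gamma\leq(\gamma+1)^2$. In case (B) we have
$1\leq k<2\gamma\leq\gamma^2$, hence
\begin{equation*}
  2c\leq k+2\gamma+\gamma^2/k\leq(\gamma+1)^2 .
\end{equation*}

Suppose now that $k\leq\gamma$, and apply Proposition \ref{genus} to the map
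of Lemma \ref{kernel}. If $q=0$, then $c+2\leq m\leq a\leq\gamma+2$ and we are
done. If $q\geq1$, then $(a-m)(b-m)\geq m^2$, that is
\begin{equation*}
  1\leq m\leq m_0:=\frac{ab}{a+b}=\frac{2k+\gamma}{k+1}.
\end{equation*}
Since $c+2\leq\gon(C)\leq m\gon(Y)\leq m(q+3)/2$, we get
\begin{equation*}
  2c\leq P(m):=\frac{ab}m-a-b+4m-4 .
\end{equation*}
The function $P$ is convex, so it is enough to bound it at $1$ and at $m_0$.
By \eqref{smallk}, $P(1)=(a-1)(b-1)-1\leq(\gamma+1)^2$. Since $\gamma\geq2$
and $k\geq1$,
\begin{equation*}
  P(m_0)=\frac{4(\gamma+k-1)}{k+1}\leq2\gamma .
\end{equation*}
This proves the lower bound.

For the second statement put $x=\sqrt{c/2}$ and $r=\lfloor x\rfloor\geq2$. The
curve of Theorem \ref{sharp}, which is constructed below, satisfies
\begin{equation*}
  \Cliff_r(C)\leq\frac{2x^2}r+2r-2=4x-2+\frac{2(x-r)^2}r<2\sqrt{2c}-1 .
\end{equation*}
\fine

\pf[ of Theorem \ref{sharp}, part 1] By \eqref{ranktwo} we may assume
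$r\geq3$. Let $E$ be a contributing bundle of rank $r$ and consider the
integers
\begin{equation*}
  s=rk,\qquad\Gamma=r\gamma=\deg E-2s,\qquad n=2r(r-1)-1 .
\end{equation*}
Note that $n<c$. Assume by contradiction that $\Gamma\leq c+n$.

A nonzero map from a generated bundle to $\OO_C$ splits. So the subsheaf of
$E$ generated by $H^0(E)$ is the direct sum of a trivial bundle and of a
generated bundle $F$ with $H^0(F^*)=0$. If $\rho=\rank F$, then
$1\leq\rho\leq r$, $h^0(F)\geq\rho+s$ and $\deg F\leq\rho b\leq\deg E$. We
apply Lemma \ref{dich} to $F$.

In case (i) there are two possibilities. If $c+2\rho s\leq\rho b$, then
\begin{equation*}
  0<c\leq\rho\bigl(\gamma-2(r-1)k\bigr)\leq r\bigl(\gamma-2(r-1)\bigr)
  =\Gamma-n-1 .
\end{equation*}
If $g-1+\rho s\leq\rho b$, then $2c\leq\rho(\gamma-(r-2)k)\leq\Gamma$. Both
contradict $\Gamma\leq c+n<2c$. So we are in case (ii), which gives
$\Gamma\geq c+g-s$. Hence
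\begin{equation}\label{slarge}
  s\geq g-n\geq2c+1-n .
\end{equation}

We now use Corollary \ref{alt}. If (A) holds, then by \eqref{slarge}
\begin{equation*}
  rc\leq\Gamma\Bigl(1+\frac\Gamma s\Bigr)\leq\frac{(c+n)(3c+1)}{2c+1-n}.
\end{equation*}
This rearranges to $(2r-3)c\leq(r+3)n+1-r+n/c$. As $n/c<1$ and the other terms
are integers,
\begin{equation*}
  (2r-3)c\leq(r+3)n+1-r=2r^3+4r^2-8r-2 .
\end{equation*}
For $r=3$ this says $c\leq21$, which is excluded. For $r\geq4$ we use
$c\geq2r^2$ and obtain $r(r-1)(r-4)+1\leq0$, which is false.

If (B) holds, then $8rc\leq17\Gamma\leq17(c+n)$, that is $(8r-17)c\leq17n$. For
$r=3$ this says $c\leq26$, which is excluded. For $r\geq4$ it is false,
because $2r^2(8r-17)>34r(r-1)>17n$. \fine

\pf[ of Theorem \ref{sharp}, part 2] We use K3 surfaces of Picard number two,
as was done in rank two in \cite{FO,LN3}. Consider the even lattice
$\Z H\oplus\Z C$ with
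\begin{equation*}
  H^2=2r^2-2,\qquad H\cdot C=c+2r^2,\qquad C^2=4c .
\end{equation*}
It has signature $(1,1)$, since $(H\cdot C)^2-H^2C^2=(c-2r^2)^2+8c>0$. Every
such lattice is the Picard lattice of a projective K3 surface $X$
\cite[Cor.~2.9]{Mo}. Composing the identification with $\pm1$ and with
reflections in $(-2)$-classes, we may assume that $C$ is nef.

For $N=xH+yC$ put $\ell=\ell(N)=x+2y$ and $t=N\cdot C$. A direct computation
gives
\begin{equation}\label{form}
  N^2=\ell\,(t-c\ell)-2x^2 .
\end{equation}
We claim that if $N\neq0$, $N^2\geq-2$ and $0\leq t\leq2c+2$, then
\begin{equation}\label{claim}
  \ell(N)=1\qquad\text{and}\qquad N\cdot C-N^2\geq c+2 .
\end{equation}
If $\ell\leq-1$ or $\ell\geq3$, then $\ell(t-c\ell)<-2$ because $c\geq8$, and
this contradicts \eqref{form}. If $\ell$ is $0$ or $2$, then $x$ is even and
$2x^2-2\leq\ell(t-c\ell)\leq4$. So $x=0$ and $N$ is $0$ or $C$, both of which
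are excluded. Hence $\ell=1$, $x$ is odd and $t-N^2=c+2x^2\geq c+2$.

\smallskip
\emph{The curve.} A nef and big class on a K3 surface is base point free
unless it has degree one on some elliptic curve \cite{SD}. By \eqref{claim}
this does not happen for $C$. So we can take for $C$ a smooth connected curve,
of genus $2c+1$. Its Clifford index $c'$ is at most $c$. Suppose $c'<c$. By
the theorem of Green and Lazarsfeld \cite{GL}, in the form given in
\cite[Lemma 8.3]{Kn}, there is then a smooth curve $N\subset X$ with
$0\leq N^2\leq c'+2$ and $c'=N\cdot C-N^2-2$. Thus
$N\cdot C\leq2c'+4\leq2c+2$, and \eqref{claim} gives $c'\geq c$, a
contradiction. So $C$ has Clifford index $c$.

\smallskip
\emph{The bundle.} Since $H^2>0$ and $H\cdot C>0$, Riemann--Roch gives
$h^0(H)\geq2$. Each irreducible component $N$ of a member of $|H|$ has
$N^2\geq-2$ and $0\leq N\cdot C\leq H\cdot C\leq2c$, so $\ell(N)=1$. As $\ell$
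is additive and $\ell(H)=1$, all members of $|H|$ are reduced and irreducible.
Hence $|H|$ has no fixed component, and its general member $D$ is a smooth
curve of genus $r^2$ \cite{SD}. By Lazarsfeld's theorem \cite{La} the general
member of a linear system of reduced irreducible curves on a K3 surface is
Brill--Noether general, so
\begin{equation*}
  h^0(A)\,h^1(A)\leq r^2\qquad\text{for all }A\in\Pic(D).
\end{equation*}
By the existence theorem there is an $A$ of degree $r^2-1$ with
$h^0(A)\geq r$. Then $h^0(A)=h^1(A)=r$. Both $A$ and $A'=K_D\otimes A^{-1}$
are generated, since removing a base point would give $h^0h^1=r(r+1)$.

Let $F$ be the Lazarsfeld--Mukai bundle of $A$ (see \cite{La}). It is defined
by the first of the following sequences, and the second is obtained by
dualizing:
\begin{equation*}
  0\to F^*\to H^0(A)\otimes\OO_X\to A\to0,\qquad
  0\to\OO_X^r\to F\to A'\to0 .
\end{equation*}
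Thus $F$ has rank $r$ and determinant $H$, and $H^0(F^*)=0$. Since
$H^1(\OO_X)=0$, it is generated and $h^0(F)=2r$. The line bundles $A(-C)$ and
$A'(-C)$ on $D$ have negative degree, and
$H^0(\OO_X(-C))=H^1(\OO_X(-C))=0$. So the two sequences give
\begin{equation*}
  H^1(F^*(-C))=0,\qquad H^0(F(-C))=0 .
\end{equation*}
It follows that $E=F|_C$ is a generated bundle with $H^0(E^*)=0$,
$h^0(E)\geq2r$ and $\deg E=c+2r^2\leq2c$.

\smallskip
\emph{Stability.} By the last assertion of Lemma \ref{dich}, every proper
subbundle $N\subset E$ has $h^0(N)\leq\rank N$. Suppose that $G=E/N$ is a
quotient bundle of rank $0<\rho<r$ with $\mu(G)\leq\mu(E)$. Then $G$ is
generated, $H^0(G^*)=0$, $\deg G\leq2c$ and
$h^0(G)\geq2r-(r-\rho)=\rho+r$. The same lemma gives
\begin{equation*}
  \mu(G)\geq\frac c\rho+2r>\frac cr+2r=\mu(E),
\end{equation*}
a contradiction. So $E$ is stable. Its slope is less than $2c=g-1$, hence it
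contributes, and $\gamma(E)\leq c/r+2r-2$. \fine

\pf[ of Theorem \ref{mercat}] Suppose that some contributing bundle has
$\gamma<c$. By \eqref{old} we have $c\geq3$.

Let $k\leq\gamma$ and apply Proposition \ref{genus} to the map of Lemma
\ref{kernel}. Since $m\leq a\leq\gamma+2<c+2$, the hypothesis forces $m=1$.
Then \eqref{smallk} gives $g\leq(\gamma+1)^2+1<(c+2)^2$, a contradiction.

Let $k>\gamma$, so that $a<3$. Take $s$ and $L$ as in Proposition \ref{proj}
and put $d=\deg L\leq as<3s$. We have $s\geq2$, as $C$ is not hyperelliptic.
The morphism defined by $|L|$ has degree at most $d/s<3$ onto its image, so by
hypothesis it is birational. The image spans a projective space of dimension
at least $s$, and Castelnuovo's bound \cite[III.2]{ACGH} gives
\begin{equation*}
  g\leq\sum_{i\geq1}\max\{0,\ d-1-i(s-1)\}.
\end{equation*}
The first three terms are at most $(a-1)s$, $(a-2)s+1$ and $1$, and the others
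vanish. Therefore
\begin{equation*}
  g\leq(2a-3)(k+\gamma)+2=k+\frac{2\gamma^2}k+3\gamma+2 .
\end{equation*}
If $k\leq2\gamma$ the right hand side is at most $6\gamma+2$. If $k>2\gamma$ it
is at most $k+4\gamma+2$, and since $2k\leq g-1-\gamma$ we get
$g\leq7\gamma+3$. In both cases $g<7c+3\leq(c+2)^2$, a contradiction. \fine

\pf[ of Theorem \ref{spectral}] For a generated bundle $F$ the map $T_F$ of
\eqref{gieseker} is called the Gieseker point of $F$. It is \emph{stable} if
its $\SL(H^0(F))$-orbit is closed and its stabilizer is finite. On a curve,
Theorem 1.1 of \cite{AGL} states that if $F$ is generated, of rank $\rho$, with
$N=h^0(F)>\rho$ and $T_F$ stable, then
\begin{equation}\label{agl}
  \Lambda:=\frac{\lambda_1\Area(C)}{4\pi}\leq\frac N{N-\rho}\,\mu(F).
\end{equation}

Let $E$ be a contributing bundle. For a nonzero subspace $W\subset H^0(E)$ let
$E_W$ be the subsheaf it generates. Among the subspaces maximizing
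$\dim W/\rank E_W$ choose one of least dimension, and put $F=E_W$. By
maximality $H^0(F)=W$ and $N/\rho\geq k+1$, and by semistability
$\mu(F)\leq b$.

We check that $T_F$ is stable, following Gieseker \cite{Gi}. Let a nontrivial
one-parameter subgroup of $\SL(W)$ act on a basis $e_1,\dots,e_N$ with weights
$w_1\leq\dots\leq w_N$, whose sum is zero. Let $\rho_j$ be the rank of the
subsheaf generated by $e_1,\dots,e_j$, with $\rho_0=0$. By the choice of $W$ we
have $\rho_j>j\rho/N$ for $0<j<N$. If $I$ is the set of indices with
$\rho_j>\rho_{j-1}$, then $T_F(\bigwedge_{j\in I}e_j)\neq0$, and summation by
parts gives
\begin{equation*}
  \sum_{j\in I}w_j
  =-\sum_{j=1}^{N-1}\Bigl(\rho_j-\frac{j\rho}N\Bigr)(w_{j+1}-w_j)<0 .
\end{equation*}
The same applies to the inverse subgroup. So $T_F$ has weights of both signs,
and it is stable by the Hilbert--Mumford criterion.

Now \eqref{agl} yields $\Lambda\leq b(1+1/k)=\gamma+2+2k+\gamma/k$. For
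$1\leq k\leq\gamma$ this is at most $\max\{2\gamma+4,3\gamma+3\}$, by convexity
in $k$. For $k\geq\gamma$ we use instead the inequalities $\Lambda\leq2\gon(C)$
of Yang and Yau \cite{YY} and $\gon(C)\leq c+3$ of Coppens and Martens
\cite{CM}, together with the bound $c\leq17\gamma/8$ of Corollary \ref{alt}.
In both cases $\Lambda\leq17\gamma/4+6$, so
$\gamma\geq\frac4{17}\Lambda-\frac32$. \fine

\section{Final remarks}

We close by pointing out what the above results leave undecided.

\medskip

For $r>\sqrt{c/2}$ we have not determined the exact minimum of $\Cliff_r$, and
the two bounds in Theorem \ref{main} differ asymptotically by a factor $2$. We
expect the examples to give the right constant, so that
$\Cliff_r(C)\geq2\sqrt{2c}-O(1)$ for all $C$ and $r$. This cannot be obtained
by improving the constant in Proposition \ref{genus}. Indeed equality holds
there for a smooth curve of bidegree $(d,d)$ on
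$\mathbb P^1\times\mathbb P^1$, with $Q=\OO(1,0)\oplus\OO(0,1)$, $S\cong Q^*$
and $a=b=d$. What is needed is a proof that a curve whose genus is well above
$ab/4$ has special linear series.

In rank three the cases $18\leq c\leq26$ of the lower bound in Theorem
\ref{sharp} also remain open, although the examples exist.

\medskip

The hypothesis on coverings in Theorem \ref{mercat} cannot be removed by
raising the genus. Let $C$ and $E$ be as in the second part of Theorem
\ref{sharp}, with $r\geq3$, and let $C'\to C$ be a double covering of
sufficiently large genus. By the Castelnuovo--Severi inequality
$\gon(C')=2\gon(C)\geq2c+4$, so $C'$ has Clifford index at least $2c+1$ by
\cite{CM}. But the pull-back of $E$ contributes, and its slope is at most
$4c/r<2c$. It would be interesting to know whether, for fixed Clifford index
and large genus, every counterexample to Mercat's conjecture is accounted for
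by a pull-back.

\small
\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. A. Griffiths and J. Harris,
\emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem{AGL} C. Arezzo, A. Ghigi and A. Loi, Stable bundles and the first
eigenvalue of the Laplacian, \emph{J. Geom. Anal.} 17 (2007), 375--386.

\bibitem{BF} B. Bakker and G. Farkas, The Mercat conjecture for stable rank 2
vector bundles on general curves, \emph{Amer. J. Math.} 140 (2018),
1277--1295.

\bibitem{Bu} D. C. Butler, Normal generation of vector bundles over a curve,
\emph{J. Differential Geom.} 39 (1994), 1--34.

\bibitem{CM} M. Coppens and G. Martens, Secant spaces and Clifford's theorem,
\emph{Compositio Math.} 78 (1991), 193--212.

\bibitem{FO} G. Farkas and A. Ortega, Higher rank Brill--Noether theory on
sections of K3 surfaces, \emph{Internat. J. Math.} 23 (2012), arXiv:1102.0276.

\bibitem{FL} S. Feyzbakhsh and C. Li, Higher rank Clifford indices of curves
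on a K3 surface, \emph{Selecta Math. (N.S.)} 27 (2021), Paper No.~48.

\bibitem{FM} M. Fulger and T. Murayama, New constructions of nef classes on
self-products of curves, arXiv:2101.09827.

\bibitem{Gi} D. Gieseker, On the moduli of vector bundles on an algebraic
surface, \emph{Ann. of Math.} 106 (1977), 45--60.

\bibitem{GL} M. Green and R. Lazarsfeld, Special divisors on curves on a K3
surface, \emph{Invent. Math.} 89 (1987), 357--370.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of
sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{Kn} A. L. Knutsen, On $k$th-order embeddings of K3 surfaces and
Enriques surfaces, \emph{Manuscripta Math.} 104 (2001), 211--237.

\bibitem{LMN} H. Lange, V. Mercat and P. E. Newstead, On an example of Mukai,
arXiv:1003.4007.

\bibitem{LN1} H. Lange and P. E. Newstead, Clifford indices for vector bundles
on curves, in \emph{Affine flag manifolds and principal bundles},
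Birkh\"auser, 2010, arXiv:0811.4680.

\bibitem{LN2} H. Lange and P. E. Newstead, Lower bounds for Clifford indices
in rank three, arXiv:0912.2618.

\bibitem{LN3} H. Lange and P. E. Newstead, Bundles of rank 2 with small
Clifford index on algebraic curves, arXiv:1105.4367.

\bibitem{La} R. Lazarsfeld, Brill--Noether--Petri without degenerations,
\emph{J. Differential Geom.} 23 (1986), 299--307.

\bibitem{Me} V. Mercat, Clifford's theorem and higher rank vector bundles,
\emph{Internat. J. Math.} 13 (2002), 785--796.

\bibitem{Mo} D. R. Morrison, On K3 surfaces with large Picard number,
\emph{Invent. Math.} 75 (1984), 105--121.

\bibitem{Ne} P. E. Newstead, Higher rank Brill--Noether theory and coherent
systems: open questions, arXiv:2108.08169.

\bibitem{PR} K. Paranjape and S. Ramanan, On the canonical ring of a curve, in
\emph{Algebraic geometry and commutative algebra in honor of Masayoshi
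Nagata}, 1987, 503--516.

\bibitem{Re} R. Re, Multiplication of sections and Clifford bounds for stable
vector bundles on curves, \emph{Comm. Algebra} 26 (1998), 1931--1944.

\bibitem{SD} B. Saint-Donat, Projective models of K-3 surfaces,
\emph{Amer. J. Math.} 96 (1974), 602--639.

\bibitem{YY} P. C. Yang and S.-T. Yau, Eigenvalues of the Laplacian of compact
Riemann surfaces and minimal submanifolds, \emph{Ann. Scuola Norm. Sup. Pisa}
7 (1980), 55--63.

\end{thebibliography}

\end{document}
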